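\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\mmod}[1]{\,\,(\text{mod}\,\,#1)}
\def\calB{{\mathcal B}}\def\calC{{\mathcal C}}\def\calE{{\mathcal E}}
\def\calF{{\mathcal F}}\def\calL{{\mathcal L}}\def\calO{{\mathcal O}}
\def\calP{{\mathcal P}}\def\calQ{{\mathcal Q}}\def\calS{{\mathcal S}}
\def\dbN{{\mathbb N}}\def\dbZ{{\mathbb Z}}\def\dbQ{{\mathbb Q}}
\def\gra{{\mathfrak a}}\def\grb{{\mathfrak b}}
\def\grp{{\mathfrak p}}\def\grP{{\mathfrak P}}
\def\eps{\varepsilon}
\def\le{\leqslant}\def\ge{\geqslant}
\def\Re{\operatorname{Re}}

\begin{document}
\title[Waring's problem]{On Waring's problem:\\ one square, three cubes and higher powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
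Let $k_1,k_2,\ldots$ be any sequence of exponents, infinitely many of them odd. We prove unconditionally that, for some $s$, every large integer is the sum of one square, three positive cubes, and $s$ positive powers with exponents $k_1,\ldots,k_s$. The same is true with five cubes in place of the square and three cubes. The sequence may grow arbitrarily fast. Hence the sum of the reciprocals of all the exponents can be brought arbitrarily close to $\frac32$ with a single square, and to $\frac53$ with no square at all.
\end{abstract}
\maketitle

\section{Introduction}
The difficulty of representing all large integers $n$ in the shape
\begin{equation}\label{1.1}
n=x_1^{k_1}+x_2^{k_2}+\ldots+x_s^{k_s}\qquad (x_i\in\dbN)
\end{equation}
is measured by the quantity $\sigma=k_1^{-1}+\ldots+k_s^{-1}$. Counting heuristics point to solubility when $\sigma>1$. The circle method in its usual form requires $\sigma>2$, even if square-root cancellation is granted, and few theorems are available in between.

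Gauss \cite{Gau1801} settled the case of three squares, and Hooley \cite{Hoo2000} treated three squares and a $k$th power. Linnik \cite{Lin1972} and Hooley \cite{Hoo1981} handled two squares and three cubes. Golubeva \cite{Gol1996,Gol2009} and Wooley \cite{Woo2013} combined two squares and two cubes with suitable higher powers. Friedlander and Wooley \cite{FW2014}, whose paper is our starting point, reached $\sigma=\frac74$ with two squares and three biquadrates. Their theorem holds in certain residue classes and assumes the Generalised Riemann Hypothesis and the Elliott-Halberstam Conjecture.

As far as we know, every result in the literature with $\sigma\le2$ involves at least two squares. For comparison, Watson's theorem \cite{Wat1972} on one square and five cubes has $\sigma=\frac{13}6$, and Linnik's seven cubes theorem \cite{Lin1943} has $\sigma=\frac73$. We show that in both of these theorems two of the cubes may be exchanged for powers whose contribution to $\sigma$ is as small as one pleases.

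\begin{theorem}\label{theorem1.1}
Let $k_1,k_2,\ldots$ be integers exceeding $1$, infinitely many of which are odd. Then there is a number $s$ such that every sufficiently large integer $n$ is represented in natural numbers in each of the forms
$$n=x^2+y_1^3+y_2^3+y_3^3+w_1^{k_1}+\ldots+w_s^{k_s}$$
and
$$n=y_1^3+y_2^3+y_3^3+y_4^3+y_5^3+w_1^{k_1}+\ldots+w_s^{k_s}.$$
\end{theorem}

No unproved hypothesis is used and no residue class is excluded. Nor is there any restriction on the growth of the exponents. This contrasts with the theorem of Fre\u{\i}man and Scourfield \cite{Sco1960}, which rests on the divergence of $\sum k_j^{-1}$. For example, with the exponents $9,27,81,\ldots$ the two equations above have $\sigma<\frac53$ and $\sigma<\frac{11}6$ respectively. Sparser sequences give the following conclusion at once.

\begin{corollary}\label{corollary1.2}
Let $\eps>0$. There is a choice of exponents, exactly one equal to $2$ and the rest larger, for which $\sigma<\frac32+\eps$ and \eqref{1.1} is soluble for all large $n$. There is also a choice of exponents, all at least $3$, for which $\sigma<\frac53+\eps$ and \eqref{1.1} is soluble for all large $n$.
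\end{corollary}

Thus one square suffices to approach the value $\frac32$ attained by three. With no square at all, one passes unconditionally below the value $\frac74$ of \cite{FW2014}.

We deduce Theorem \ref{theorem1.1} from a more precise statement. It allows one of the cubes to be replaced by higher powers, and it shows that the number of summands need not grow with the largest exponent.

\begin{theorem}\label{theorem1.3}
Let $a,d,h_1,\ldots,h_t$ be integers exceeding $1$, with $d$ odd and
\begin{equation}\label{1.2}
\prod_{i=1}^t\Bigl(1-\frac1{h_i}\Bigr)\le\frac23.
\end{equation}
There is a number $r$, depending only on $a$, $d$ and $t$, with the following property. For each odd $k\ge3$, every sufficiently large integer $n$ is represented in natural numbers in both of the forms
\begin{align}
n&=x^2+y_1^3+y_2^3+\sum_{i=1}^tz_i^{h_i}+u^a+v^d+\sum_{j=1}^rw_j^k,\label{1.3}\\
n&=y_1^3+y_2^3+y_3^3+y_4^3+\sum_{i=1}^tz_i^{h_i}+u^a+v^d+\sum_{j=1}^rw_j^k.\label{1.4}
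\end{align}
\end{theorem}

Condition \eqref{1.2} is met by a single cube, by two biquadrates, or by two fifth powers. Both $r$ and the point beyond which $n$ is represented are effectively computable. Our value of $r$ is very large, and we have not tried to reduce it. The argument needs a pair of cubes, so it does not remove the hypotheses from the theorem of \cite{FW2014} itself.

Like the arguments of Linnik, Golubeva and Wooley, ours begins with the identity
\begin{equation}\label{1.5}
(A+T)^3+(A-T)^3=2A^3+6AT^2.
\end{equation}
The classical procedure is to fix $A$ and to appeal to the theory of ternary quadratic forms. We have only the binary form $x^2+6AT^2$, which for fixed $A$ represents almost no integers. We therefore choose the integer first and the form afterwards. The apparent objection is that altering $A$ alters the term $2A^3$, and with it the integer to be represented. In \S2 we overcome this by a polynomial identity in which high powers compensate exactly for the variation of $2A^3$. The field $\dbQ(\sqrt{-6A})$ may then be selected freely from a large family. In \S3 we find many fields in which all prime factors of our integer split. In \S4 we show that, for almost all of these fields, the class group presents no obstruction. The theorems are proved in \S5.

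Several ingredients have precedents. Our identity was suggested by the one with which Mahler \cite{Mah1936} disproved Hypothesis K for cubes. The use of higher powers to solve a congruence to a large modulus, governed by the product in \eqref{1.2}, follows \cite{Lin1943,Gol2009,Woo2013}. The large sieve is applied in \S3 as in Linnik's work \cite{Lin1942} on the least quadratic non-residue, and in \S4 as in the extension of that work by Duke and Kowalski \cite{DK2000}. Small prime factors were used to move between classes of binary forms by Bredikhin and Linnik \cite{BL1966}. For recent progress by the circle method, which concerns values of $\sigma$ exceeding $2$, see \cite{BW2023,CD2026,Dav2026,Mer2026}.

\section{A polynomial identity and congruence conditions}
We fix $a,d,h_1,\ldots,h_t$ as in Theorem \ref{theorem1.3}. The following identity, which does not involve $k$, is what allows us to vary the binary form.

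\begin{lemma}\label{lemma2.1}
There exist polynomials $B_1,B_2\in\dbZ[\xi]$ with positive constant terms, and natural numbers $c_0,c_1,\ldots,c_{ad}$, all depending only on $a$ and $d$, such that
\begin{equation}\label{2.1}
2(6\xi)^3+B_1(\xi)^a+B_2(\xi)^d+\sum_{j=1}^{ad}c_j\xi^j=c_0.
\end{equation}
\end{lemma}

\begin{proof}
Write $S_m=\xi+\xi^2+\ldots+\xi^m$. Let $M$ be a large integer, and put
$$B_1=M^{2d}-S_d\quad\text{and}\quad B_2=M^{2a-4}(1-MS_a).$$
Both $B_1^a$ and $B_2^d$ have degree $ad$, so we may write
$$B_1^a+B_2^d=b_0-\sum_{j=1}^{ad}b_j\xi^j,$$
with $b_j\in\dbZ$ and $b_0>0$. Let $\delta_j$ and $\tau_j$ denote the coefficients of $\xi^j$ in $S_d$ and $S_a^d$ respectively. Since $d$ is odd, we have $-B_2^d=M^{(2a-4)d}(MS_a-1)^d$. The binomial theorem therefore gives, for $1\le j\le ad$,
$$b_j=a\delta_jM^{(2a-2)d}+\tau_jM^{(2a-3)d}+O_{a,d}\bigl(M^{(2a-3)d-1}\bigr).$$
The numbers $\delta_j$ and $\tau_j$ are non-negative. Moreover $\delta_j=1$ for $1\le j\le d$, and $\tau_j\ge1$ for $d\le j\le ad$. Hence each $b_j$ tends to infinity with $M$. Fix $M$ so that every $b_j$ exceeds $432$. Then \eqref{2.1} holds with $c_3=b_3-432$ and with $c_j=b_j$ for $j\ne3$.
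\end{proof}

We now introduce notation that remains in force to the end of the paper. Let $k\ge3$ be odd, and let $n$ be sufficiently large in terms of $a,d,k$ and the $h_i$. Implied constants may depend on these exponents, and $o(1)$ refers to the limit $n\to\infty$. The letters $p$ and $\ell$ denote primes. Put
$$H=adkh_1\cdots h_t,\qquad \calL=\log n,\qquad Z=\calL^{1/2},\qquad J=k\lceil\calL^{1/4}\rceil,$$
and define
$$\calP=\{p\in(Z,2Z]:p\equiv2\mmod{k}\}\quad\text{and}\quad P=\prod_{p\in\calP}p.$$
As $k$ is odd and fixed, the prime number theorem for arithmetic progressions gives $|\calP|\asymp Z/\log Z$ and $\log P\asymp Z$. Thus $P$ exceeds any fixed power of $\calL$, while
\begin{equation}\label{2.2}
P^J=n^{o(1)}.
\end{equation}
For $p\in\calP$ we have $(k,p-1)=1$ and $p\nmid H$.

The variables $z_i$ serve to make the part of $n$ that remains divisible by a large power of $P$. It is convenient to put $h_{t+1}=k$.

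\begin{lemma}\label{lemma2.2}
There is a number $\eta\in(0,\frac1{20})$, independent of $n$, with the following property. Let $n_0$ be an integer with $n/2\le n_0\le n$, and let $\Lambda$ be a power of $P$ with $\Lambda\le n^{1/3+\eta}$. Then there are natural numbers $z_i$, $w_i$ and $m_0$ such that
$$n_0=\sum_{i=1}^{t+1}\bigl(z_i^{h_i}+w_i^k\bigr)+\Lambda m_0\quad\text{and}\quad\tfrac12n^{1-\eta}\le\Lambda m_0\le2n^{1-\eta}.$$
\end{lemma}

\begin{proof}
Put $\theta_0=1$ and $\theta_i=\theta_{i-1}(1-1/h_i)$ for $1\le i\le t+1$. By \eqref{1.2} we have $\theta_{t+1}<\frac23$. We may therefore choose $\eta\in(0,\frac1{20})$ so that
$$(1-2h_1\eta)(1-\theta_{t+1})>\tfrac13+\eta.$$
Write $N=n^{1-2h_1\eta}$, and let $q_i$ be the largest power of $P^H$ not exceeding $N^{1-\theta_i}$. Then $q_0=1$ and $q_{i-1}\mid q_i$. By \eqref{2.2},
\begin{equation}\label{2.3}
q_i=N^{1-\theta_i+o(1)}\quad\text{and}\quad q_i/q_{i-1}=N^{\theta_{i-1}/h_i+o(1)}.
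\end{equation}
In particular $q_{t+1}\ge\Lambda$, and so $\Lambda\mid q_{t+1}$.

We construct successively integers $n_1,\ldots,n_{t+1}$ with $q_i\mid n_i$. Given $n_{i-1}$, put $b=n_{i-1}/q_{i-1}$. Every residue modulo $P$ is a $k$th power, so there is an integer $w$ with $1\le w\le P$ and $b-w^k\equiv1\mmod{P}$. Modulo any power of $P$, the classes congruent to $1$ modulo $P$ form a group of order coprime to $h_i$. Hence the congruence
\begin{equation}\label{2.4}
z^{h_i}\equiv b-w^k\mmod{q_i/q_{i-1}}
\end{equation}
is soluble. With a positive solution $z$ to be specified below, we put
$$z_i=q_{i-1}^{1/h_i}z,\qquad w_i=q_{i-1}^{1/k}w,\qquad n_i=n_{i-1}-z_i^{h_i}-w_i^k.$$
Here $z_i$ and $w_i$ are natural numbers, because $q_{i-1}$ is an $H$th power, and \eqref{2.4} shows that $q_i\mid n_i$. For every $i$ we have $w_i^k\le N^{1+o(1)}$.

When $i\ge2$, we take $1\le z\le q_i/q_{i-1}$. Then \eqref{2.3} gives $z_i^{h_i}\le N^{1+o(1)}$. When $i=1$, we take the largest solution of \eqref{2.4} not exceeding $(n_0-n^{1-\eta})^{1/h_1}$. Since $q_1\le n^{1/h_1-2\eta}$, this solution is positive, and
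$$n_0-z_1^{h_1}=n^{1-\eta}+O\bigl(q_1n^{1-1/h_1}\bigr)=n^{1-\eta}+O\bigl(n^{1-2\eta}\bigr).$$
As $N\le n^{1-4\eta}$, it follows that $n_{t+1}=n^{1-\eta}+O(n^{1-2\eta})$. We take $m_0=n_{t+1}/\Lambda$.
\end{proof}

\section{Exceptional moduli}
In this section $m$ is an integer satisfying
\begin{equation}\label{3.1}
n^{1/2}\le m\le n\quad\text{and}\quad m\equiv1\mmod{6},
\end{equation}
and all estimates are uniform in $m$. Put
$$U=n^{1/(3k)}\quad\text{and}\quad g(w)=m-6^{k-2}w^k.$$
Then $1<g(w)<n$ for $1\le w\le U$. We seek a value of $g$ whose prime factors all split in many imaginary quadratic fields. The first step is to limit the number of these prime factors.

\begin{lemma}\label{lemma3.1}
There is an integer $R\ge3k$, depending only on $k$, such that $g(w)$ has no prime factor smaller than $n^{1/R}$ for $\gg U\calL^{-k}$ natural numbers $w\le U$.
\end{lemma}

\begin{proof}
Let $\rho(q)$ be the number of roots of $g$ modulo $q$. By \eqref{3.1} we have $\rho(2)=\rho(3)=0$. For $p\ge5$ we have $\rho(p)\le(k,p-1)$, which is an odd divisor of $p-1$. Hence $\rho(p)\le\min\{k,p/2\}$ for all $p$. Also, the number of $w\le U$ with $q\mid g(w)$ differs from $U\rho(q)/q$ by at most $\rho(q)$.

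We apply the fundamental lemma of the sieve \cite[Lemma 6.3]{IK2004}, in dimension $k$ and with level $U^{1/2}=(n^{1/R})^{R/(6k)}$. When $R$ is large in terms of $k$, it shows that the number in question is at least
$$U\bigl(1-Ce^{-R/(6k)}\bigr)\prod_{p<n^{1/R}}\Bigl(1-\frac{\rho(p)}p\Bigr)-\sum_{q<U^{1/2}}\mu^2(q)\rho(q),$$
where $C$ depends only on $k$. The product is $\gg\calL^{-k}$, and the last sum is $O(U^{1/2}\calL^k)$. It suffices to fix $R$ so large that also $Ce^{-R/(6k)}\le\frac12$.
\end{proof}

With this value of $R$, we define
$$L=\calL^{8R}\quad\text{and}\quad\calQ=\{\ell\in(L,2L]:\ell\equiv3\mmod{4}\},$$
so that $|\calQ|\asymp L/\log L$. Our fields will be $\dbQ(\sqrt{-\ell})$ with $\ell\in\calQ$. By quadratic reciprocity, an odd prime $p$ splits in such a field if and only if $\bigl(\frac p\ell\bigr)=1$.

The next lemma is a form of Linnik's argument \cite{Lin1942}.

\begin{lemma}\label{lemma3.2}
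Let $\calS$ be a non-empty set of primes not exceeding $Y$. Let $\theta>0$ and $Q\ge1$, and let $\nu$ be a natural number with $Y^\nu\ge Q^2$. Then the number of primitive Dirichlet characters $\chi$, of conductor at most $Q$, for which
$$\Bigl|\sum_{p\in\calS}\chi(p)\Bigr|\ge\theta|\calS|$$
does not exceed $2\bigl(\nu Y\theta^{-2}|\calS|^{-1}\bigr)^\nu$.
\end{lemma}

\begin{proof}
The $\nu$th power of the sum over $p$ has the shape $\sum_{b\le Y^\nu}\alpha_b\chi(b)$, where $0\le\alpha_b\le\nu!$ and $\sum_b\alpha_b=|\calS|^\nu$. The large sieve inequality \cite[Theorem 7.13]{IK2004} gives
$$\sum_{q\le Q}\ \sum_{\substack{\chi\bmod q\\ \chi\text{ primitive}}}\Bigl|\sum_{b\le Y^\nu}\alpha_b\chi(b)\Bigr|^2\le(Y^\nu+Q^2)\sum_b\alpha_b^2\le2(\nu Y|\calS|)^\nu.$$
Each character to be counted contributes at least $(\theta|\calS|)^{2\nu}$ to the left hand side.
\end{proof}

\begin{lemma}\label{lemma3.3}
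There is a natural number $w\le U$ with the property that, for at least $2^{-R-1}|\calQ|$ primes $\ell\in\calQ$, every prime factor of $g(w)$ splits in $\dbQ(\sqrt{-\ell})$.
\end{lemma}

\begin{proof}
Let $\calE$ be the set of squarefree integers $q$ with $1<q\le n$ and
$$\Bigl|\sum_{\ell\in\calQ}\Bigl(\frac q\ell\Bigr)\Bigr|\ge2^{-R-1}|\calQ|.$$
The summand is the value at $\ell$ of the primitive character attached to $\dbQ(\sqrt q)$. This character has conductor at most $4n$, and it determines $q$. We apply Lemma \ref{lemma3.2} with
$$\calS=\calQ,\qquad Y=2L,\qquad Q=4n,\qquad \nu=\Bigl\lceil\frac{2\log(4n)}{\log(2L)}\Bigr\rceil\le\frac{3\calL}{8R\log\calL}.$$
Since $\nu Y/|\calQ|\ll\nu\log L\ll\calL$, we obtain
$$|\calE|\le n^{3/(8R)+o(1)}\le n^{1/(2R)}.$$

Suppose that $q\in\calE$ divides one of the values $g(w)$ supplied by Lemma \ref{lemma3.1}. Then $q\ge n^{1/R}$, and $q$ has at most $R$ prime factors. The number of $w\le U$ with $q\mid g(w)$ is therefore at most
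$$k^R(U/q+1)\le2k^RUn^{-1/R},$$
where we have used $R\ge3k$. On summing over $q$, we lose only $O(Un^{-1/(2R)})$ values of $w$. Hence there is a value $g(w)$ that has no prime factor below $n^{1/R}$ and no divisor in $\calE$.

Let $\omega\le R$ be the number of distinct prime factors of this value. None of them is $2$ or a member of $\calQ$. The number of $\ell\in\calQ$ for which they all split is thus
\begin{align*}
\sum_{\ell\in\calQ}\prod_{p\mid g(w)}\frac12\Bigl(1+\Bigl(\frac p\ell\Bigr)\Bigr)
&=2^{-\omega}\sum_{q\mid g(w)}\mu^2(q)\sum_{\ell\in\calQ}\Bigl(\frac q\ell\Bigr)\\
&\ge2^{-\omega}\bigl(1-2^{\omega-R-1}\bigr)|\calQ|\ge2^{-R-1}|\calQ|.\qedhere
\end{align*}
\end{proof}

\section{Exceptional class groups}
Lemma \ref{lemma3.3} makes $g(w)$ the norm of an ideal, whereas we require a value of the particular form $X^2+\ell^kT^2$. We show that for almost all $\ell$ this is achieved on multiplying by $P^{2J}$. It is essential that this multiplier does not depend on $\ell$.

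We first recall some classical facts. Let $\ell\in\calQ$ and $F=\dbQ(\sqrt{-\ell})$. Since $k$ is odd, the ring $\dbZ[\sqrt{-\ell^k}]$ is the order of conductor $f=2\ell^{(k-1)/2}$ in $F$. Its class group $\calC_\ell$ may be identified with a quotient of the group of fractional ideals of $F$ prime to $f$. The subgroup factored out is generated by the ideals $(\alpha)$, where $\alpha\in\calO_F$ is congruent modulo $f$ to a rational integer prime to $f$ (see \cite[Propositions 7.20 and 7.22]{Cox2013}). We use the following properties.

\smallskip
\noindent(i) If an integral ideal prime to $f$ has trivial class in $\calC_\ell$, then its norm has the form $X^2+\ell^kT^2$ with $X,T\in\dbZ$.

\smallskip
\noindent(ii) A character $\chi$ of $\calC_\ell$ is a ray class character modulo $f$, and it is trivial on ideals generated by rational integers prime to $f$. In particular, when $p\nmid f$ splits as $\grp\bar\grp$, one has $\chi(\bar\grp)=\overline{\chi(\grp)}$.

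\smallskip
\noindent(iii) The order of $\calC_\ell$ is odd, and is $O(L^k)$. Indeed, by \cite[Theorem 7.24]{Cox2013} it equals $h_F\ell^{(k-1)/2}$ or $3h_F\ell^{(k-1)/2}$. Here the class number $h_F$ of $F$ is at most $\ell$, and it is odd by genus theory.

\smallskip
Call $\ell\in\calQ$ \emph{exceptional} if $\calC_\ell$ has a non-trivial character $\psi$ such that $\Re\psi(\grp)\ge\frac12$ for every prime ideal $\grp$ lying above a split prime $p\in\calP$.

\begin{lemma}\label{lemma4.1}
Suppose that $\ell\in\calQ$ is not exceptional. Let $y$ be an odd natural number all of whose prime factors split in $\dbQ(\sqrt{-\ell})$. Then there are integers $X\ge1$ and $T\ge0$ with
$$P^{2J}y=X^2+\ell^kT^2.$$
\end{lemma}

\begin{proof}
There is an integral ideal $\gra$ of norm $y$, and it is prime to $f$. Let $\calP_1$ be the set of primes in $\calP$ that split, and for each of these fix a factorisation $(p)=\grp\bar\grp$. The other primes of $\calP$ are inert, since $2Z<\ell$. For any integers $e_p$ with $0\le e_p\le2J$, the ideal
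$$\grb=\prod_{p\in\calP_1}\grp^{e_p}\bar\grp^{\,2J-e_p}\prod_{p\in\calP\setminus\calP_1}(p)^J$$
is prime to $f$ and has norm $P^{2J}$. Give it the weight $\prod_{p\in\calP_1}4^{-J}\binom{2J}{e_p}$, and let $\Omega$ be the total weight of those $\grb$ for which $\gra\grb$ has trivial class. By orthogonality, the binomial theorem and (ii),
$$|\calC_\ell|\,\Omega=\sum_\chi\chi(\gra)\prod_{p\in\calP_1}\bigl(\Re\chi(\grp)\bigr)^{2J},$$
the sum being over all characters of $\calC_\ell$.

If $\chi$ is non-trivial, then so is $\chi^2$, by (iii). Since $\ell$ is not exceptional, there is a prime $p\in\calP_1$ with $\Re\chi^2(\grp)<\frac12$. For this prime we have
$$\bigl(\Re\chi(\grp)\bigr)^2=\tfrac12\bigl(1+\Re\chi^2(\grp)\bigr)<\tfrac34.$$
Consequently $|\calC_\ell|\,\Omega\ge1-|\calC_\ell|(3/4)^J$. The right hand side is positive, because $|\calC_\ell|\ll\calL^{8Rk}$ and $J\ge\calL^{1/4}$. Thus some $\gra\grb$ has trivial class, and (i) supplies $X$ and $T$. Finally $X\ne0$, since $\ell\nmid Py$.
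\end{proof}

\begin{lemma}\label{lemma4.2}
The number of exceptional primes in $\calQ$ is $o(|\calQ|)$.
\end{lemma}

\begin{proof}
Put $\nu=512kR$ and $Y=(2Z)^\nu$. Then $\nu$ is independent of $n$, and $Y\ge L^{32k}$.

If fewer than $\frac14|\calP|$ primes of $\calP$ split in $\dbQ(\sqrt{-\ell})$, then
$$\sum_{p\in\calP}\Bigl(\frac p\ell\Bigr)\le-\tfrac12|\calP|.$$
Since $(2Z)^\nu\ge(2L)^2$, Lemma \ref{lemma3.2} shows that this happens for only $O((\log\calL)^\nu)$ primes $\ell\in\calQ$. Let $\calF$ be the set of the remaining exceptional primes. For each $\ell\in\calF$, fix a character $\psi_\ell$ as in the definition of an exceptional prime.

Define a multiplicative function $\lambda_\ell$, supported on squarefree integers, by
$$\lambda_\ell(p)=\begin{cases}\psi_\ell(\grp)+\psi_\ell(\bar\grp),&\text{when $p$ is odd and splits as $\grp\bar\grp$,}\\0,&\text{otherwise.}\end{cases}$$
By (ii) this function is real, and $|\lambda_\ell(p)|\le2$. It is non-negative on $\calP$, and it is at least $1$ on a quarter or more of $\calP$. Let $\calB$ be the set of products of $\nu$ distinct members of $\calP$. Then $\calB\subseteq[1,Y]$, and
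\begin{equation}\label{4.1}
\sum_{b\in\calB}\lambda_\ell(b)\ge\binom{\lceil|\calP|/4\rceil}{\nu}\gg|\calB|\gg Y(\log\calL)^{-\nu}.
\end{equation}
We sum over $\ell\in\calF$, apply Cauchy's inequality, and then extend the sum over $b$ by positivity. This gives
\begin{equation}\label{4.2}
|\calF|^2|\calB|\ll\sum_{b=1}^\infty e^{-b/Y}\Bigl(\sum_{\ell\in\calF}\lambda_\ell(b)\Bigr)^2=\sum_{\ell_1,\ell_2\in\calF}\Xi(\ell_1,\ell_2),
\end{equation}
where
$$\Xi(\ell_1,\ell_2)=\sum_{b=1}^\infty\lambda_{\ell_1}(b)\lambda_{\ell_2}(b)e^{-b/Y}.$$
Since $\lambda_\ell(b)^2$ is bounded by the fourfold divisor function, we have
\begin{equation}\label{4.3}
\Xi(\ell,\ell)\ll Y(\log Y)^3.
\end{equation}

Suppose now that $\ell_1\ne\ell_2$. Write $F_i$, $f_i$ and $\psi_i$ for the field, conductor and character belonging to $\ell_i$. The compositum $E=F_1F_2$ has degree $4$ and discriminant $D_E=(\ell_1\ell_2)^2$. Define a ray class character of $E$, to the modulus $f_1f_2$, by
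$$\Psi=(\psi_1\circ N_{E/F_1})(\psi_2\circ N_{E/F_2}).$$
We claim that $\Psi$ is non-trivial. Choose an ideal $\gra$ of $F_1$, prime to $f_1f_2$, with $\psi_1(\gra)\ne1$. The norm of $\gra\calO_E$ to $F_1$ is $\gra^2$, and its norm to $F_2$ is generated by the rational integer $N\gra$. Hence (ii) gives $\Psi(\gra\calO_E)=\psi_1(\gra)^2$, and this differs from $1$ by (iii).

The Hecke $L$-function $L(s,\Psi)$ is therefore entire. We need only the following crude form of the convexity bound (see \cite[Chapter 5]{IK2004}). For $\Re s\ge\frac34$, one has
\begin{equation}\label{4.4}
L(s,\Psi)\ll D_E(f_1f_2)^4(1+|s|)^4\ll L^{4k}(1+|s|)^4.
\end{equation}

For every prime $p$, the coefficient of $p^{-s}$ in $L(s,\Psi)$ is $\lambda_{\ell_1}(p)\lambda_{\ell_2}(p)$. Indeed, both vanish unless $p$ is odd and splits in both $F_1$ and $F_2$. In the latter case $p$ splits completely in $E$. The four primes $\grP$ above it then correspond, through the two relative norms, to the four pairs of primes above $p$ in $F_1$ and $F_2$, which gives the assertion. It follows that
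$$\sum_{b=1}^\infty\lambda_{\ell_1}(b)\lambda_{\ell_2}(b)b^{-s}=L(s,\Psi)G(s)\qquad(\Re s>1),$$
where
$$G(s)=\prod_p\Bigl(\bigl(1+\lambda_{\ell_1}(p)\lambda_{\ell_2}(p)p^{-s}\bigr)\prod_{\grP\mid p}\bigl(1-\Psi(\grP)(N\grP)^{-s}\bigr)\Bigr).$$
Each factor of the outer product is $1+O(p^{-2\Re s})$, with an absolute constant. So $G$ is holomorphic and uniformly bounded for $\Re s\ge\frac34$. By Mellin inversion, a shift of contour and \eqref{4.4}, we obtain
\begin{equation}\label{4.5}
\Xi(\ell_1,\ell_2)=\frac1{2\pi i}\int_{(3/4)}\Gamma(s)L(s,\Psi)G(s)Y^s\,{\rm d}s\ll L^{4k}Y^{3/4}\le Y^{7/8}.
\end{equation}

Inserting \eqref{4.3} and \eqref{4.5} into \eqref{4.2}, and recalling \eqref{4.1}, we find that
$$|\calF|^2Y(\log\calL)^{-\nu}\ll|\calF|\,Y(\log\calL)^3+|\calF|^2Y^{7/8}.$$
The last term is of smaller order than the left hand side. Hence $|\calF|\ll(\log\calL)^{\nu+3}$, and the lemma follows because $|\calQ|\gg\calL$.
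\end{proof}

Lemma \ref{lemma3.3} provides a fixed positive proportion of the primes in $\calQ$, so by Lemma \ref{lemma4.2} one of these is not exceptional. Since $g(w)$ is odd, Lemma \ref{lemma4.1} applies with $y=g(w)$, and we arrive at the following statement.

\begin{lemma}\label{lemma4.3}
Whenever $m$ satisfies \eqref{3.1}, there exist $\ell\in\calQ$, natural numbers $w$ and $X$, and an integer $T\ge0$, such that
$$P^{2J}\bigl(m-6^{k-2}w^k\bigr)=X^2+\ell^kT^2.$$
\end{lemma}

\section{The proofs of Theorems \ref{theorem1.1} and \ref{theorem1.3}}
We begin with Theorem \ref{theorem1.3}. Take $c_0,\ldots,c_{ad}$ from Lemma \ref{lemma2.1}, and put
$$r_0=c_1+\ldots+c_{ad}\quad\text{and}\quad r=r_0+t+218.$$
Let $W$ be the largest power of $P^H$ with $(c_0+432)W^6\le n/2$, and define
$$V=WP^{-k}\quad\text{and}\quad\Lambda=V^2P^{2J}.$$
By \eqref{2.2}, we have
\begin{equation}\label{5.1}
W=n^{1/6+o(1)},\qquad V=n^{1/6+o(1)},\qquad\Lambda=n^{1/3+o(1)}.
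\end{equation}
In particular, the exponent of $P$ in $W$ tends to infinity with $n$. Both $V$ and $\Lambda$ are powers of $P$. Since $k$ divides $H$ and $J$, the number $\Lambda$ is a perfect $k$th power.

We first rescale the identity \eqref{2.1}. For any $\ell\in\calQ$, put $\xi=(\ell/P^2)^k$ and multiply through by $W^6$. Since $\xi=o(1)$ uniformly in $\ell$, both $B_1(\xi)$ and $B_2(\xi)$ are positive. Their denominators divide a bounded power of $P$. Hence
$$u=W^{6/a}B_1(\xi),\qquad v=W^{6/d}B_2(\xi),\qquad A=6\xi W^2=6\ell^kV^2$$
are natural numbers. Likewise, for $1\le j\le ad$, the number
$$\xi^jW^6=\bigl(\ell^jP^{-2j}W^{6/k}\bigr)^k$$
is the $k$th power of a natural number. Thus, for every $\ell\in\calQ$, we have a representation in natural numbers
\begin{equation}\label{5.2}
c_0W^6=2A^3+u^a+v^d+\sum_{j=1}^{r_0}w_j^k,\quad\text{with}\quad A=6\ell^kV^2.
\end{equation}
The left hand side does not depend on $\ell$. We may therefore subtract it from $n$ now and choose $\ell$ later.

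Put $\kappa=0$ when seeking the representation \eqref{1.3}, and $\kappa=1$ when seeking \eqref{1.4}. Define
\begin{equation}\label{5.3}
n_0=n-c_0W^6-432\kappa V^6,
\end{equation}
so that $n/2\le n_0\le n$. In view of \eqref{5.1}, Lemma \ref{lemma2.2} applies. Since $h_{t+1}=k$, it gives
\begin{equation}\label{5.4}
n_0=\sum_{i=1}^tz_i^{h_i}+\Sigma_1+\Lambda m_0,
\end{equation}
where $\Sigma_1$ is a sum of $t+2$ positive $k$th powers. Moreover $\Lambda m_0\le2n^{1-\eta}$, and $m_0\ge n^{3/5}$ because $\eta<\frac1{20}$.

As $216\mid6^k$, every residue modulo $216$ is attained by a sum of $215$ terms, each equal to $1^k$ or $6^k$. Choose such a sum $\Sigma_2$ with $m_0-\Sigma_2\equiv36\mmod{216}$, and write $m_0=\Sigma_2+36m$. Then $m$ satisfies \eqref{3.1}. Take $\ell$, $w$, $X$ and $T$ from Lemma \ref{lemma4.3}, and let $A=6\ell^kV^2$. We obtain
\begin{align}
\Lambda m_0&=\Lambda\Sigma_2+\Lambda(6w)^k+36V^2(X^2+\ell^kT^2)\notag\\
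&=\Sigma_3+(6VX)^2+6AT^2,\label{5.5}
\end{align}
where $\Sigma_3=\Lambda\Sigma_2+\Lambda(6w)^k$ is a sum of $216$ positive $k$th powers. By \eqref{5.1},
$$36V^2(X^2+\ell^kT^2)\le2n^{1-\eta}<V^6,$$
and therefore
\begin{equation}\label{5.6}
1\le X<V^2\quad\text{and}\quad0\le T<V^2<A.
\end{equation}

We now use \eqref{5.2} with this same prime $\ell$. Combining it with \eqref{5.3}, \eqref{5.4}, \eqref{5.5} and \eqref{1.5}, and relabelling the $k$th powers, we reach the equation
\begin{align*}
n=(6VX)^2+432\kappa V^6&+(A+T)^3+(A-T)^3\\
&+\sum_{i=1}^tz_i^{h_i}+u^a+v^d+\sum_{j=1}^rw_j^k.
\end{align*}
The number of $k$th powers is $r_0+(t+2)+216=r$, which depends only on $a$, $d$ and $t$. When $\kappa=0$, this is the representation \eqref{1.3}. When $\kappa=1$, a second application of \eqref{1.5} gives
$$(6VX)^2+432V^6=(6V^2+X)^3+(6V^2-X)^3,$$
and we obtain \eqref{1.4}. In both cases \eqref{5.6} shows that the square and the cubes are positive. This proves Theorem \ref{theorem1.3}.

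It remains to deduce Theorem \ref{theorem1.1}. Take $t=1$ and $h_1=3$, so that \eqref{1.2} holds. Let $a$ and $d$ be the first two odd terms of the sequence $(k_j)$, and let $r$ be the number supplied by Theorem \ref{theorem1.3}. Let $k$ be the product of the next $r$ odd terms, and let $s$ be the index of the last of them. A $k$th power is a $k_j$th power for each of these $r$ indices $j$. We set the variables belonging to the other $s-r-2$ indices equal to $1$. Theorem \ref{theorem1.3}, applied to $n-(s-r-2)$, then yields both of the required representations.

\begin{thebibliography}{99}

\bibitem{BL1966}
B. M. Bredikhin and Yu. V. Linnik, \emph{Asymptotic behaviour and ergodic properties of solutions of the generalized Hardy-Littlewood equation}, Mat. Sb. (N.S.) \textbf{71} (1966), 145--161.

\bibitem{BW2023}
J. Br\"udern and T. D. Wooley, \emph{On Waring's problem: beyond Fre\u{\i}man's theorem}, arXiv:2302.12920.

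\bibitem{CD2026}
S. Chow and R. Dietmann, \emph{A linear bound in Waring's problem}, arXiv:2611.29821.

\bibitem{Cox2013}
D. A. Cox, \emph{Primes of the form $x^2+ny^2$}, 2nd edition, Wiley, Hoboken, NJ, 2013.

\bibitem{Dav2026}
M. Davidson, \emph{Efficient differencing and linear bounds in the Waring-Siegel problem}, arXiv:2611.38310.

\bibitem{DK2000}
W. Duke and E. Kowalski, \emph{A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations}, Invent. Math. \textbf{139} (2000), 1--39.

\bibitem{FW2014}
J. B. Friedlander and T. D. Wooley, \emph{On Waring's problem: two squares and three biquadrates}, Mathematika \textbf{60} (2014), 153--165; arXiv:1211.1823.

\bibitem{Gau1801}
C. F. Gauss, \emph{Disquisitiones arithmeticae}, Leipzig, 1801.

\bibitem{Gol1996}
E. P. Golubeva, \emph{On nonhomogeneous Waring equations}, J. Math. Sci. (New York) \textbf{89} (1998), 955--957.

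\bibitem{Gol2009}
E. P. Golubeva, \emph{A bound for the representability of large numbers by ternary forms, and nonhomogeneous Waring equations}, J. Math. Sci. (New York) \textbf{157} (2009), 543--552.

\bibitem{Hoo1981}
C. Hooley, \emph{On Waring's problem for two squares and three cubes}, J. Reine Angew. Math. \textbf{328} (1981), 161--207.

\bibitem{Hoo2000}
C. Hooley, \emph{On Waring's problem for three squares and an $l$th power}, Asian J. Math. \textbf{4} (2000), 885--903.

\bibitem{IK2004}
H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, American Mathematical Society, Providence, RI, 2004.

\bibitem{Lin1942}
Yu. V. Linnik, \emph{A remark on the least quadratic non-residue}, C. R. (Doklady) Acad. Sci. URSS (N.S.) \textbf{36} (1942), 119--120.

\bibitem{Lin1943}
Yu. V. Linnik, \emph{On the representation of large numbers as sums of seven cubes}, Mat. Sb. (N.S.) \textbf{12} (1943), 218--224.

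\bibitem{Lin1972}
Yu. V. Linnik, \emph{Additive problems involving squares, cubes and almost primes}, Acta Arith. \textbf{21} (1972), 413--422.

\bibitem{Mah1936}
K. Mahler, \emph{Note on Hypothesis K of Hardy and Littlewood}, J. London Math. Soc. \textbf{11} (1936), 136--138.

\bibitem{Mer2026}
L. Mermet, \emph{Representation by sums of even unlike powers}, arXiv:2611.37693.

\bibitem{Sco1960}
E. J. Scourfield, \emph{A generalization of Waring's problem}, J. London Math. Soc. \textbf{35} (1960), 98--116.

\bibitem{Wat1972}
G. L. Watson, \emph{On sums of a square and five cubes}, J. London Math. Soc. (2) \textbf{5} (1972), 215--218.

\bibitem{Woo2013}
T. D. Wooley, \emph{On Waring's problem: some consequences of Golubeva's method}, J. London Math. Soc. (2) \textbf{88} (2013), 699--715; arXiv:1212.6873.

\end{thebibliography}
\end{document}
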